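\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Convex corners always scatter, but some cones do not}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Abstract}
We prove that, in any dimension, a penetrable medium with a conical point scatters every incident wave if the cone is properly contained in a half-space, or properly contains one. The cross-section needs no regularity, and the contrast need only have a nonzero limit at the vertex. The theorem also covers outward cusps and all convex bodies whose boundary is not $C^1$. The half-space is a sharp threshold. We construct a cone in $\R^3$, with analytic cross-section and arbitrarily close to a half-space, and a medium with a jump at its vertex that has a non-scattering wavenumber.

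\section{Introduction}
A penetrable body can be invisible to a well chosen wave. For a homogeneous ball this happens at infinitely many wavenumbers. Bl{\aa}sten, P\"aiv\"arinta and Sylvester \cite{BPS} discovered that a right angle corner rules it out, at every wavenumber and for every incident wave. In this paper we ask which other corners have that effect. The difficulty is that the incident wave may vanish to high order at the corner. If it does not vanish there, the theory of the obstacle problem applies, as Cakoni and Vogelius \cite{CV} and Salo and Shahgholian \cite{SS21} have shown.

For arbitrary incident waves, P\"aiv\"arinta, Salo and Vesalainen \cite{PSV} treated convex sectors in the plane and all but countably many convex circular cones in $\R^3$. Elschner and Hu \cite{EH15,EH18} treated planar corners, and edges and circular cones in $\R^3$. Bl{\aa}sten and Pohjola \cite{BP} considered star-shaped cones inside a half-space of $\R^3$, and proved that they scatter after an arbitrarily small deformation. The work closest to ours is that of Salo and Shahgholian \cite{SS25}. For H\"older continuous contrasts they show that convex or piecewise $C^1$ planar domains scatter unless they are $C^1$, and that edges scatter in every dimension. They leave vertices in dimensions $n\ge3$ open, and ask for a description of the blowup limits there. See \cite{CVsurvey} for a recent survey.

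We will show that, wherever a non-scattering medium with a jump touches a supporting hyperplane, its Lebesgue density is exactly $1/2$. We assume neither a Lipschitz boundary nor a tangent cone. This settles convex vertices in all dimensions and removes the deformation from the result of \cite{BP}. Reentrant vertices are covered too, and in the plane no geometric hypothesis is needed at all.

It is natural to expect that every cone other than a half-space scatters. Our second result is that this is false in $\R^3$. Non-scattering corners are known when the principal part of the operator has a contrast \cite{CVX}, and so are non-scattering inward cusps \cite{SS21}. We know of no earlier non-scattering conical point at which only the refractive index jumps.

Both results come from an overdetermined problem on the unit sphere. If the incident wave vanishes to order $N$, this problem carries a quadratic form that is negative on the spherical harmonics of degree $N+1$, and on those of no other degree. When the cone is disjoint from its antipodal image, a reflection removes that degree, and the problem becomes rigid. When the cone may cross the hyperplane slightly, there is enough freedom to drill three thin conical holes in a half-space and to compensate for them by bending its boundary.\\

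We use the model of \cite{BPS}. The \emph{contrast} $m$ is bounded and compactly supported. The \emph{incident wave} $v$ and the outgoing \emph{scattered wave} $u$ satisfy
\begin{align}
(\Delta+k^2)v&=0,\label{free}\\
(\Delta+k^2)u&=k^2m(v+u).\label{helm}
\end{align}
We say that $m$ \emph{always scatters} if $u$ has a nonzero far field for every $k>0$ and every solution $v\not\equiv0$ of \eqref{free} in a connected neighborhood of $\supp m$. We call $k$ a \emph{non-scattering wavenumber} if the far field vanishes for some nonzero Herglotz wave $v(x)=\int_{S^{n-1}}g(\omega)e^{ik\omega\cdot x}d\omega$, with $g\in L^2$.

Our results have limits. We do not treat contrasts that vanish at the vertex, as \cite{EH18} does, or the weak singularities of \cite{LHY}. In our example the contrast is not constant and the cone is not a Lipschitz graph. For Lipschitz graph cones in $n\ge3$ that satisfy none of the conditions of Definition \ref{adm}, we leave the question of \cite{SS25} open.

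\section{Which Corners Scatter}
Given a measurable set $D\subset\R^n$ and a point $x_0$, put $D_r=(D-x_0)/r$. We call a family of sets $A_r$ \emph{negligible} if $|A_r\cap B_1|\to0$ as $r\to0$. Half-spaces always have the origin on their boundary. We say that $D$ is \emph{flat} at $x_0$ if $D_r\triangle\Pi_r$ is negligible for some half-spaces $\Pi_r$, and \emph{full} at $x_0$ if $\R^n\setminus D_r$ is negligible.

\begin{definition}\label{adm}
The point $x_0$ is \emph{admissible} for $D$ if at least one of the following holds:
\begin{enumerate}[a)]
\item $D_r\cap(-D_r)$ is negligible;
\item $\Pi_r\setminus D_r$ is negligible for some half-spaces $\Pi_r$;
\item $D_r\triangle(-D_r)$ is negligible;
\item $n=2$.
\end{enumerate}
\end{definition}
Condition a) holds if, near $x_0$, the set $D$ lies on one side of a $C^1$ hypersurface through $x_0$. Condition b) holds if its complement does.

\begin{theorem}\label{main}
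Let $n\ge2$ and $k\ne0$, and let $B$ be a ball centered at $x_0$. Suppose that
\begin{enumerate}[i)]
\item $m=\varphi\chi_D$ in $B$, where $\varphi\in L^\infty(B;\mathbb C)$ is continuous and nonzero at $x_0$, and $D$ meets every neighborhood of $x_0$ in positive measure;
\item $x_0$ is admissible for $D$;
\item $v\not\equiv0$ and $u\in H^2(B)$ solve \eqref{free} and \eqref{helm} in $B$, and $u=0$ a.e.\ in $B\setminus D$.
\end{enumerate}
Then $D$ is flat or full at $x_0$. In particular, its density at $x_0$ exists and equals $1/2$ or $1$.
\end{theorem}

The main theorem of \cite{BPS} is the case where $D$ is a rectangle, $\varphi$ is smooth, and $u$ is an interior transmission eigenfunction extended by zero.

\begin{corollary}\label{cor}
Suppose that $m$ satisfies i), and that almost every point of $B\setminus D$ lies in the unbounded component of $\R^n\setminus\supp m$. Then $m$ always scatters in each of the following cases:
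\begin{enumerate}[1)]
\item $x_0$ is admissible and $D$ is neither flat nor full there;
\item $D$ has density zero at $x_0$, as at an outward cusp;
\item $D_r$ converges locally in measure to a cone that lies in a half-space or contains one, and that is not a.e.\ equal to a half-space or to $\R^n$;
\item $D$ is a convex body with more than one supporting hyperplane at $x_0$.
\end{enumerate}
In particular, if $D$ is a convex body whose boundary is not $C^1$, and the bounded function $\varphi$ is continuous and nonzero at each point of $\partial D$, then $\varphi\chi_D$ always scatters.
\end{corollary}
\begin{proof}
If the far field vanishes, then $u=0$ in the unbounded component, by Rellich's lemma and analyticity \cite{CK}. So iii) holds, and 1) follows. Cases 2) and 3) are instances of 1). If $D$ is convex, then $D_r$ increases to the tangent cone, which is a half-space only if the supporting hyperplane is unique. This gives 4). Finally, a convex body with a unique supporting hyperplane at every boundary point has $C^1$ boundary.
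\end{proof}

Hypothesis ii) cannot be dropped, and the half-space in 3) cannot be replaced by any wider circular cone.

\begin{theorem}\label{example}
For every $k>0$ and $\epsilon>0$ there are an open cone $\mathcal C\subset\{x\in\R^3: x_3>-\epsilon|x|\}$ and a real $\varphi\in C_c^\infty(\R^3)$ such that
\begin{enumerate}[i)]
\item $\mathcal C\cap S^2$ is bounded by finitely many disjoint analytic curves, and $\mathcal C$ is not a half-space;
\item $\varphi(0)\neq0$, and $|\varphi|<1$ on $\mathcal C$;
\item $k$ is a non-scattering wavenumber for $m=\varphi\chi_{\mathcal C}$.
\end{enumerate}
\end{theorem}

Here is the plan for Theorem \ref{main}. As in \cite{SS25}, we rescale $u$ at the rate set by the incident wave, and use an energy of Weiss type \cite{Weiss} to see that the limits are homogeneous. The same homogeneous problem appears, in biharmonic form, in \cite{EH18}. We then need to classify its solutions, and to show, with no regularity of $D$, that the limits exist and are not zero.

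Let $S=S^{n-1}$. Let $\HH_j$ be the space of real homogeneous harmonic polynomials of degree $j$, which we also view as functions on $S$. Put $\lambda_j=j(j+n-2)$ and $L_j=\Delta_S+\lambda_j$. For $0\ne H\in\HH_N$ and measurable $G\subset S$, the homogeneous problem asks for a real $w$ with
\begin{equation}\label{cone}
w\in H^2(S),\qquad L_{N+2}w=H\chi_G,\qquad w=0\ \text{ a.e.\ in }S\setminus G .
\end{equation}
We will often use that the first and second derivatives of an $H^2$ function vanish a.e.\ on its zero set. For instance, \eqref{cone} implies that $G=\{w\neq0\}$ up to a null set.

\begin{theorem}\label{cones}
Suppose that \eqref{cone} holds and that, up to null sets, a) $G\cap(-G)=\emptyset$, or b) $G$ contains a hemisphere, or c) $G=-G$, or d) $n=2$. Then, up to a null set, $G$ is empty, a hemisphere, or all of $S$.
\end{theorem}

From now on $x_0=0$. Let $P$, of degree $N$, be the first nonzero homogeneous term in the Taylor series of $v$. Put $v_r(x)=r^{-N}v(rx)$ and $u_r(x)=r^{-N-2}u(rx)$. Then
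\begin{equation}\label{scaled}
(\Delta+k^2r^2)v_r=0,\qquad(\Delta+k^2r^2)u_r=k^2\varphi(rx)\chi_{D_r}(v_r+r^2u_r).
\end{equation}
Since $v_r\to P$ in $C^\infty_{loc}$, the polynomial $P$ is harmonic, as was noted in \cite{BPS}.

\begin{proposition}\label{est}
Assume i) and iii) of Theorem \ref{main}, and that $D$ is not full at $0$. Then
\begin{enumerate}[A)]
\item there are $Y_r\in\HH_{N+2}+i\HH_{N+2}$ such that, on every fixed ball, $u_r-Y_r$ stays bounded and $r^2u_r\to0$ uniformly as $r\to0$;
\item $\liminf_{r\to0}|D_r\cap B_1|>0$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Assume that $D$ is not full. After multiplying $u$ and $v$ by a constant, we may assume that $H=\Re(k^2\varphi(0)P)$ is not zero.

\emph{Limits.} Let $r_j\to0$ and $z_j=\Re(u_{r_j}-Y_{r_j})$. Passing to a subsequence, either $\Re Y_{r_j}$ is bounded, in which case we replace it by zero, or its norm tends to infinity. By A) and \eqref{scaled}, the $z_j$ are locally bounded and $\Delta z_j=H\chi_{D_{r_j}}+o(1)$ locally uniformly. Along a further subsequence, $z_j\to z$ in $C^1_{loc}$ and weakly in $H^2_{loc}$, and $\chi_{D_{r_j}}$ has a weak-$*$ limit $\nu$. Thus $\Delta z=H\nu$.

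In the first case $z(1-\nu)=0$, while $\nu=0$ a.e.\ on $\{z=0\}$, so $\nu=\chi_{\{z\ne0\}}$. In the second case $\Re Y_{r_j}$ is bounded on $B_R\setminus D_{r_j}$ for each $R$. By \eqref{remez} below, the measure of this set tends to zero, so $\nu=1$. A weak limit of characteristic functions that is itself a characteristic function is a strong limit. In both cases, therefore, there is a set $\Omega$ with
\begin{equation}\label{limit}
\chi_{D_{r_j}}\to\chi_\Omega\text{ in }L^1_{loc},\qquad\Delta z=H\chi_\Omega,\qquad z=0\text{ a.e.\ outside }\Omega .
\end{equation}

\emph{Energy.} For a real $C^1$ function $z$, write $\psi(t,\omega)=e^{(N+2)t}z(e^{-t}\omega)$ and
\[
E_z(t)=\int_S\Big(\tfrac12|\nabla_S\psi|^2-\tfrac12\lambda_{N+2}\psi^2+H\psi-\tfrac12\psi_t^2\Big).
\]
Adding $Y\in\HH_{N+2}$ to $z$ does not change $E_z$, because $L_{N+2}Y=0$ and $Y\perp H$. So, with $E=E_{\Re u}$ and $r_j=e^{-t_j}$, we have $E(t_j+t)\to E_z(t)$ locally uniformly in $t$.

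The equation in \eqref{limit} reads $\psi_{tt}-(2N+n+2)\psi_t+L_{N+2}\psi=H\chi_\Omega$. Since $\psi_t=0$ a.e.\ outside $\Omega$,
\[
E_z'(t)=\int_S(H-L_{N+2}\psi-\psi_{tt})\psi_t=-(2N+n+2)\int_S\psi_t^2 .
\]
Thus $E_z$ is nonincreasing. If it is constant on an interval, then $\psi=w(\omega)$ there. In the corresponding shell, $\Omega$ is then the cone over a set $G$, and \eqref{cone} holds. By ii) and \eqref{limit}, Theorem \ref{cones} applies to $G$. Multiplying \eqref{cone} by $w$, and then by $H$, we find that on this interval
\[
E_z=\frac12\int_SHw=\frac1{2(\lambda_{N+2}-\lambda_N)}\int_GH^2 .
\]
As $H^2$ is even, this equals $0$, $E_*$ or $2E_*$, according to whether $G$ is empty, a hemisphere or $S$. Here $E_*>0$ depends only on $H$.

\emph{Conclusion.} We claim that $E(t)$ has a limit as $t\to\infty$. If not, choose $\liminf E<a<b<\limsup E$ with $a\notin\{0,E_*,2E_*\}$. There are $t_j\to\infty$ and $t_j'>t_j$ with $E(t_j)=a$, $E(t_j')=b$, and $E\ge a$ on $[t_j,t_j']$. Take a limit $z$ along a subsequence of $e^{-t_j}$. By locally uniform convergence, $t_j'-t_j\ge\tau$ for some $\tau>0$ along this subsequence. Hence $E_z(0)=a$ and $E_z\ge a$ on $[0,\tau]$. Being nonincreasing, $E_z$ equals $a$ on that interval, which contradicts the choice of $a$.

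It follows that every $E_z$ is constant, with the same value. So the sets $\Omega$ are all empty, or all half-spaces, or all equal to $\R^n$. The first possibility contradicts B), and the last would make $D$ full. Hence $D$ is flat.
\end{proof}

We prove Proposition \ref{est} in Section \ref{secest} and Theorem \ref{cones} in Section \ref{seccones}. Sections \ref{secexotic} and \ref{secexample} contain the example.

\section{Estimates for Non-scattering Waves}\label{secest}
If $T$ is a polynomial of degree at most $d$, and $F\subset B_r$ has measure at least $cr^n$, then
\begin{equation}\label{remez}
\norm{T}_{L^\infty(B_r)}\le C(c,d,n)\norm{T}_{L^\infty(F)} .
\end{equation}
This follows from scaling and compactness, since the zero set of a nonzero polynomial is null. The idea of subtracting a harmonic polynomial at each scale comes from \cite{ALS}.

\begin{proof}[Proof of Proposition \ref{est} A)]
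After a dilation, $\overline{B_1}\subset B$. By elliptic regularity $u\in W^{2,p}(B_1)$ for all $p<\infty$, and $|\Delta u|\le C(|x|^N+|u|)$. Suppose that $|\Delta u|\le C|x|^d$ for some integer $0\le d\le N$. This is true for $d=0$.

Let $h_r$ be harmonic in $B_r$ and equal to $u$ on $\partial B_r$. The maximum principle gives $|u-h_r|\le Cr^{d+2}$ in $B_r$. Hence $|\nabla^{d+3}(h_r-h_{2r})|\le C/r$ in $B_{r/2}$. Summing over the scales $r,2r,4r,\dots$ gives $|\nabla^{d+3}h_r|\le C/r$ in $B_{r/2}$. So the Taylor polynomial $T_r$ of $h_{2r}$ of degree $d+2$, which is harmonic, satisfies
\[
|u-T_r|\le Cr^{d+2}\quad\text{in }B_r .
\]
Its homogeneous parts therefore obey $\norm{T_r^j-T_s^j}\le Cr^{d+2-j}$ for $r/2\le s\le r$. It follows that $\norm{T_r^{d+2}}\le C\log(1/r)$, and that for $j\le d+1$ the part $T_r^j$ is within $Cr^{d+2-j}$ of a limit.

Since $D$ is not full, $|B_r\setminus D|\ge cr^n$ along a sequence $r\to0$. For these $r$, \eqref{remez} gives $|T_r|\le Cr^{d+2}$ in $B_r$, so the limits are zero. Thus, for all small $r$,
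\[
|u-T_r^{d+2}|\le Cr^{d+2}\quad\text{and}\quad|u|\le Cr^{d+2}\log(1/r)\qquad\text{in }B_r .
\]
If $d<N$, the second bound lets us replace $d$ by $d+1$. When $d=N$ we take $Y_r=T_r^{N+2}$, and note that $Y_{Rr}-Y_r$ is bounded for each fixed $R$.
\end{proof}

For part B) we combine the fourth order form of the transmission problem (see \cite{PS}) with a De Giorgi iteration.

\begin{proof}[Proof of Proposition \ref{est} B)]
Let $r$ be small; the constants below do not depend on it. Put $A(t)=|D_r\cap B_t|$ and $I(t)=\norm{u_r}^2_{H^2(B_t)}$, and let $\frac12\le s<t\le1$. We may assume that $A(1)\le\frac12|B_1|$. Then A) and \eqref{remez} bound $Y_r$, hence $u_r$ on $B_2$, and so $I(1)\le C$.

Because $u_r$ and $\nabla u_r$ vanish a.e.\ outside $D_r$, the H\"older and Sobolev inequalities give
\begin{equation}\label{sob}
\norm{u_r}_{H^1(B_t)}\le CA(t)^\gamma I(t)^{1/2},\qquad\gamma=\tfrac1{2n}.
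\end{equation}
By \eqref{scaled},
\begin{equation}\label{vu}
k^2\varphi(0)v_r=\frac{\varphi(0)}{\varphi(rx)}\Delta u_r+O(|u_r|)\quad\text{in }D_r\cap B_1,
\end{equation}
and the quotient is within $\frac12$ of $1$. Let $\eta\in C_c^\infty(B_t)$ be a standard cutoff, equal to one on $B_s$. The equation for $v_r$ gives $\int v_r(\Delta+k^2r^2)(\eta\overline{u_r})=0$. The integrand vanishes a.e.\ outside $D_r$, so we may insert \eqref{vu}. Taking real parts,
\[
\norm{\Delta u_r}^2_{L^2(B_s)}\le C(t-s)^{-2}\norm{u_r}_{H^1(B_t)}I(t)^{1/2}.
\]
Using this at the radius $(s+t)/2$, together with \eqref{sob} and the interior $H^2$ estimate, we obtain
\begin{equation}\label{cacc}
I(s)\le C(t-s)^{-4}A(t)^\gamma I(t).
\end{equation}

Next we bound $A$ by $I$. Choose a unit vector $e$ with $P(e)\ne0$, so that $\partial_e^N\Re(v_r/P(e))\ge\frac12$ in $B_1$. If $N\ge1$, the one-dimensional sublevel set estimate, on lines parallel to $e$, gives $|\{|v_r|\le\tau\}\cap B_1|\le C\tau^{1/N}$. So $|v_r|\ge c|F|^N$ on at least half of any measurable $F\subset B_1$. This is obvious if $N=0$. With $F=D_r\cap B_t$, \eqref{vu} yields
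\begin{equation}\label{AI}
A(t)^{2N+1}\le CI(t),\qquad \tfrac12\le t\le1.
\end{equation}
By \eqref{cacc} and \eqref{AI}, the numbers $I_j=I(\frac12+2^{-j-2})$ satisfy
\[
I_0\le CA(1)^\gamma,\qquad I_{j+1}\le C16^jI_j^{1+\gamma'},\qquad\gamma'=\tfrac{\gamma}{2N+1}.
\]
If $A(1)$ is below a fixed positive constant, induction gives $I_j\le16^{-j/\gamma'}I_0$. Then $I(\frac12)=0$, so $A(\frac12)=0$, contrary to i).
\end{proof}

\section{Proof of Theorem \ref{cones}}\label{seccones}
For real $f\in H^2(S)$, with components $f_j\in\HH_j$, define
\[
q(f)=\int_SL_Nf\;L_{N+2}f=\sum_j(\lambda_j-\lambda_N)(\lambda_j-\lambda_{N+2})\norm{f_j}_{L^2}^2 .
\]
The coefficient is negative for $j=N+1$, zero for $j=N$ and $j=N+2$, and positive otherwise. In particular, $q$ is unchanged by adding elements of $\mathcal B=\HH_N\oplus\HH_{N+2}$. If $w$ solves \eqref{cone}, then $L_Nw=0$ a.e.\ outside $G$, and so
\begin{equation}\label{qzero}
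q(w)=\int_GH\,L_Nw=\int_SH\,L_Nw=0 .
\end{equation}
Write $\tilde f(x)=(-1)^Nf(-x)$. The function $f+\tilde f$ has no component of degree $N+1$. Hence
\begin{equation}\label{parity}
q(f+\tilde f)\ge0,\quad\text{with equality only if }f+\tilde f\in\mathcal B .
\end{equation}

\begin{lemma}\label{reflect}
Suppose that $f\in H^2(S)$ vanishes a.e.\ outside a set $F$ with $|F\cap(-F)|=0$. Then $q(f)\ge0$. If $q(f)=0$, then $f$ agrees a.e.\ on $F$ with an element of $\mathcal B$.
\end{lemma}
\begin{proof}
At almost every point, one of $f$ and $\tilde f$ vanishes together with its first and second derivatives. So $q(f+\tilde f)=2q(f)$, and \eqref{parity} applies.
\end{proof}

The orthogonality argument in the next lemma is that of Brelot and Choquet \cite{BC}.

\begin{lemma}\label{poly}
If a solution of \eqref{cone} agrees a.e.\ on $G$ with some $W\in\mathcal B$, then, up to a null set, $G$ is empty, a hemisphere, or $S$.
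\end{lemma}
\begin{proof}
We may assume that $W\ne0$. Extend $w$ and $W$ to $\R^n$, homogeneously of degree $N+2$. Then $W$ is a polynomial, and $w\in C^1$ by elliptic regularity. Write $W=Q^2R$, with real homogeneous polynomials $Q$ and $R$, and $R$ square-free. If $\deg Q\ge2$, then $\deg R\le N-2$, so $0=\int_SWR=\int_SQ^2R^2$, which is absurd. Thus $\deg Q\le1$.

As $R$ is square-free, the algebraic set $\Sigma=\{R=0,\nabla R=0\}$ has codimension at least two. So the components of $\{Q\ne0\}\setminus\Sigma$ are, up to null sets, either $\R^n$ or two half-spaces. On each component $(W,\nabla W)$ never vanishes. The continuous function $(w,\nabla w)$ equals $0$ or $(W,\nabla W)$ at almost every point, and hence at every point. By connectedness, one alternative holds throughout each component. So $\{w\neq0\}$ is a.e.\ a union of components.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cones}]
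Case a) follows from \eqref{qzero} and the two lemmas.

In case c), the function $(w+\tilde w)/2$ also solves \eqref{cone}. It belongs to $\mathcal B$ by \eqref{qzero} and \eqref{parity}, so Lemma \ref{poly} applies to it.

In case b), let $S_\pm=S\cap\{\pm x_n>0\}$ and suppose that $G\supset S_-$. The function $f=w-H/(\lambda_{N+2}-\lambda_N)$ satisfies $q(f)=0$, and $L_{N+2}f=0$ in $S_-$. Expand $f$ in spherical harmonics of $x'/|x'|$, where $x'=(x_1,\dots,x_{n-1})$. Let $f'$ collect the terms of degree $\ell\le N+1$, and let $f''=f-f'$. (If $n=2$, then $f''=0$.) This orthogonal splitting commutes with $\Delta_S$, so $q(f')+q(f'')=0$. Elements of $\HH_{N+1}$ contain only degrees $\ell\le N+1$. Hence $q(f'')\ge0$, with equality only if $f''\in\mathcal B$.

On $S_-$, each of the finitely many terms of $f'$ is a smooth separated solution of the equation $L_{N+2}f=0$. The solutions of the resulting ordinary differential equation that are regular at the south pole form a one-dimensional space. As $\ell\le N+2$, that space comes from a spherical harmonic of degree $N+2$. So $f'=Y$ on $S_-$ for some $Y\in\HH_{N+2}$, a fact that is also clear when $n=2$. Lemma \ref{reflect}, with $F=S_+$, gives $q(f')=q(f'-Y)\ge0$.

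Both $q(f')$ and $q(f'')$ must therefore vanish, and the two equality cases show that $w$ is a polynomial on $S_+$. If $S\setminus G$ has positive measure, this polynomial vanishes on $S_+$, and $G=S_-$.

In case d), $G$ agrees a.e.\ with the open set $\{(w,w')\ne0\}$. If this set is not the whole circle, let $I$ be one of its component arcs. Then $w\chi_I$ solves \eqref{cone} with $I$ in place of $G$, and $I$ satisfies a) or b). So every such arc has length $\pi$ or $2\pi$, and the theorem follows.
\end{proof}

\section{An Exceptional Cone}\label{secexotic}
In this section $n=3$, $N=18$ and $L=L_{20}=\Delta_S+420$. We write $x_1+ix_2=\rho e^{i\theta}$, and use the longitude $\theta$ and the latitude $y$ on $S$. The upper hemisphere is $S_+=\{y>0\}$.

\begin{theorem}\label{exotic}
For every $\epsilon>0$ there is a solution $(H,G,w)$ of \eqref{cone}, with $G\subset\{y>-\epsilon\}$ open and not a hemisphere, such that $G$ is bounded by finitely many disjoint analytic curves and $w\in C^\infty(\overline G)$. Moreover, $H>0$ on $\partial G$, and $0$ is a regular value of $H|_S$.
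\end{theorem}

We start from a hemisphere solution that has an isolated interior zero. We perturb $H$ so that this solution dips below zero, and let an obstacle problem open a hole there. The hole creates finitely many solvability conditions, which we meet by bending the equator.

Except for the test functions $Z$ below, all functions and measures in this section are real and invariant under $\theta\mapsto\theta+2\pi/3$. Let $\mathcal V$ be the invariant part of $\HH_{18}$. For $H\in\mathcal V$ there is a unique homogeneous polynomial $P_H$ of degree $20$ that is divisible by $x_3^2$ and satisfies $\Delta P_H=H$; one solves successively for the coefficients of the powers of $x_3$. On the sphere, $LP_H=H$.

\begin{lemma}\label{seed}
There are $H^*\in\mathcal V$, equal to $2+\cos18\theta$ on the equator, and a point $\omega\in S_+$ other than the pole, such that $P_{H^*}|_S$ has a nondegenerate local minimum with value $0$ at $\omega$. The linear functional $H\mapsto P_H(\omega)$ on $\mathcal V$ is not zero.
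\end{lemma}
\begin{proof}
The polynomial
\[
U=\sum_{j=0}^9\frac{(-1)^jx_3^{2j+1}}{(2j+1)!}\Delta^j\big(\rho^{18}(2+\cos18\theta)\big)
\]
is harmonic. It is negative at $(0,0,1)$, where only the term $j=9$ survives. For $\ell=3,9,15$, let $M_\ell=\rho^\ell\cos\ell\theta\,(x_3^{20-\ell}+c_\ell\rho^2x_3^{18-\ell}+\cdots)$ be the solid harmonic of degree $20$. It is odd in $x_3$, so $Q_\ell=M_\ell-x_3\partial_3M_\ell$ is divisible by $x_3^3$. For any real $b_\ell$, the polynomial $P=\frac12x_3U+\sum b_\ell Q_\ell$ equals $P_H$ with $H=\partial_3U-2\sum b_\ell\partial_3^2M_\ell$. This $H$ has the required values on the equator, and differentiation shows that
\begin{equation}\label{ident}
\Delta P-\frac2{x_3}\partial_3P=-\frac U{x_3}.
\end{equation}
At the point $x^*=(\rho,0,1)$,
\[
(Q_\ell,\ \rho\partial_\rho Q_\ell,\ \partial_\theta^2Q_\ell)=(\ell-19)\rho^\ell\big((1,\ell,-\ell^2)+O(\rho^2)\big).
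\]
Fix $\rho>0$ so small that these three vectors are independent, $Q_3(x^*)\ne0$ and $U(x^*)<0$. Choose the $b_\ell$ so that $P=\partial_\rho P=0$ and $\rho^{-2}\partial_\theta^2P=-U/2$ at $x^*$.

Since $P$ is homogeneous and even in $x_2$, we have $\nabla P(x^*)=0$. The Hessian at $x^*$ annihilates $x^*$, and has the eigenvector $(0,1,0)$ with eigenvalue $-U(x^*)/2$. By \eqref{ident} its trace is $-U(x^*)$, so the third eigenvalue is also $-U(x^*)/2>0$. Take $\omega=x^*/|x^*|$. The last assertion holds because $Q_3(x^*)\neq0$.
\end{proof}

Let $d(x)$ be the distance from $x\in S$ to the three rotated copies of $\omega$. Let $O=\{d<d_0\}$, with $d_0$ so small that $O$ consists of three discs with disjoint closures in $S_+$, that $H^*>0$ and $P_{H^*}\ge cd^2$ on $\overline O$, and that the first Dirichlet eigenvalue of $O$ exceeds $420$. Fix $0\le\eta\in C_c^\infty(O)$, equal to one near $\{d=0\}$.

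Let $\mathcal Y$ be the space of invariant elements of $\HH_{20}$ that are odd in $x_3$. By odd reflection, this is the kernel of the Dirichlet problem for $L$ on $S_+$. We give it the norm $|Y|=(\int\eta Y^2)^{1/2}$. Below, $F$ denotes a function in $C^{1/2}(S)$ supported in $\overline O$, and $\norm F$ is its H\"older norm.

\begin{proposition}\label{outer}
For $(H,Y,F)$ near $(H^*,0,0)$, with $H\in\mathcal V$ and $Y\in\mathcal Y$, there are $\beta\in\mathcal Y$, a $C^1$ domain $G_f=\{y>f(\theta)\}$ and $W\in C^2(\overline{G_f})$ such that
\[
LW=H+F+\eta\beta\ \text{ in }G_f,\qquad W=|\nabla W|=0\ \text{ on }\partial G_f .
\]
The objects $\beta$, $f$ and $W|_{\overline O}$ depend smoothly on $(H,Y,F)$, and, uniformly in $H$,
\begin{gather}
\norm f_\infty\le C(|Y|+\norm F),\qquad\norm{W-P_H-Y}_{C^2(\overline O)}\le C(|Y|^2+\norm F),\label{close}\\
\int(F+\eta\beta)Y\le-c|Y|^4+C|Y|\norm F(|Y|+\norm F).\label{quartic}
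\end{gather}
\end{proposition}
\begin{proof}
\emph{Existence.} We fix the domain by a change of variables that depends on the unknown, in the spirit of \cite{KN,BHL}. Write $P=P_H$, and $H=H_0(\theta)+H_1(\theta)y+O(y^2)$, so that $P_y=H_0y+O(y^2)$. Let $\eta_0(y)$ be a cutoff that equals one near $y=0$ and is supported in a strip, disjoint from $\overline O$, where $P_y/y>0$. For small $g\in C^{2,1/2}(\overline{S_+})$ vanishing on the equator, put
\[
\xi=-\eta_0g/P_y,\qquad\Psi(\theta,y)=(\theta,y+\xi),\qquad W\circ\Psi=P+(1-\eta_0)g .
\]
We have $g/y=\int_0^1g_y(\theta,ty)dt\in C^{1,1/2}$. Differentiating $g=y\cdot(g/y)$ twice shows that $y\nabla^2(g/y)\in C^{1/2}$. Hence $\xi\in C^{1,1/2}$ and $y\nabla^2\xi\in C^{1/2}$, and both are bounded linear functions of $g$. The map $\Psi$ is a diffeomorphism onto $\overline{G_f}$, where $f=-g_y(\cdot,0)/H_0$, and $W$ has zero Cauchy data.

In the chain rule for $(\nabla^2W)\circ\Psi$, second derivatives of $\xi$ occur only linearly and multiplied by $\nabla(W\circ\Psi)$. Near the equator this factor is $\nabla P$, which is $y$ times a smooth function. So $W\in C^2(\overline{G_f})$, and $\mathcal N(H,g)=(LW-H)\circ\Psi$ is a smooth map into $C^{1/2}(\overline{S_+})$, with $\mathcal N(H,0)=0$. To first order in $g$ we have $W=P+(1-\eta_0)g-\xi P_y=P+g$. Hence $D_g\mathcal N(H,0)=L$.

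Write $g=Y+g'$ with $g'$ orthogonal to $\mathcal Y$ in $L^2(S_+)$. By the Fredholm alternative, $(g',\beta)\mapsto Lg'-\eta\beta$ is an isomorphism onto $C^{1/2}(\overline{S_+})$. The implicit function theorem now solves $\mathcal N(H,Y+g')=F+\eta\beta$. Since $LY=0$, the solution satisfies $(g',\beta)=O(|Y|^2+\norm F)$. This proves everything except \eqref{quartic}.

\emph{The quartic term.} Suppose that $LZ=0$ away from the south pole. Green's formula, applied to $W$ on $G_f$ and to $P$ on $S_+$, gives
\begin{equation}\label{green}
\int(F+\eta\beta)Z=\int_0^{2\pi}\!\!\int_0^{f(\theta)}HZ\cos y\,dy\,d\theta .
\end{equation}
Take $Z=Y$, which vanishes at $y=0$. Replacing $F$ by $0$ changes $f$ by $O(\norm F)$, so it changes the right side by at most the last term in \eqref{quartic}. We may therefore assume that $F=0$.

Write $Y=p(\theta)y+O(|Y|y^3)$ and $f=f_1+f_2+O(|Y|^3)$, where $f_1=-p/H_0$ and $f_2$ is quadratic in $Y$. Put $a=p^2/H_0=H_0f_1^2$. Since $H$ and $Y$ have even degree, the shift $\theta\mapsto\theta+\pi$ preserves $H_0$ and $a$, and changes the signs of $H_1$, $p$ and $f_1$. For $Z\in\mathcal Y$, the quadratic term on the right of \eqref{green} is $\frac12\int aZ_y(\theta,0)d\theta$, which vanishes by this symmetry. Hence $\beta=O(|Y|^3)$. For $Z=Y$, the same symmetry gives
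\begin{equation}\label{four}
\int\eta\beta Y=\int\big(\tfrac12H_0pf^2+\tfrac13H_1pf^3\big)d\theta+O(|Y|^5)=-\int aH_0f_2\,d\theta+O(|Y|^5).
\end{equation}

To find $f_2$, let $\ell$ be even, and let $Z=Z_\ell(y)e^{-i\ell\theta}$, with $Z_\ell$ real, be the separated solution that is regular at the north pole. If $|\ell|\le20$, it is a spherical harmonic that is even in $y$, so $Z_\ell'(0)=0$. If $|\ell|>20$, then $\ell^2>420$, and
\[
-Z_\ell(0)Z_\ell'(0)=\int_0^{\pi/2}\Big(Z_\ell'^2+\Big(\frac{\ell^2}{\cos^2y}-420\Big)Z_\ell^2\Big)\cos y\,dy>0 .
\]
We can thus normalize $Z_\ell(0)=1$ and write $Z_\ell'(0)=-\kappa_\ell$, where $\kappa_\ell=0$ for $|\ell|\le20$ and $\kappa_\ell>0$ otherwise. As $\beta=O(|Y|^3)$, the quadratic term of \eqref{green} is
\[
0=\int\big(H_0f_2+\tfrac12(H_1-\kappa_\ell H_0)f_1^2\big)e^{-i\ell\theta}d\theta .
\]
The term with $H_1$ integrates to zero. So the $\ell$th Fourier coefficient of $H_0f_2$ is $\frac12\kappa_\ell\hat a_\ell$, and
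\begin{equation}\label{sum}
\int aH_0f_2\,d\theta=\pi\sum_{\ell\text{ even}}\kappa_\ell|\hat a_\ell|^2 .
\end{equation}

Suppose that \eqref{sum} vanishes when $H=H^*$. Then $a$ is a trigonometric polynomial, and $p^2=a\,(2+\cos18\theta)$. As a Laurent polynomial in $e^{i\theta}$, the last factor has $36$ distinct nonzero complex roots, and $p$ must vanish at each of them. But $p$ contains only the frequencies $\pm3,\pm9,\pm15$, so it has at most $30$ such roots unless it is zero. Hence $p=0$, and $Y=0$. The left side of \eqref{sum} is continuous in $(H,Y)$ and quartic in $Y$, so it is at least $c|Y|^4$ for $H$ near $H^*$. With \eqref{four}, this proves \eqref{quartic}.
\end{proof}

We will use two classical results on free boundaries in the plane.
\begin{enumerate}[(R1)]
\item \cite{Caf,Blank} Let $0\le w\le M$ solve $\Delta w=g\chi_{\{w>0\}}$ in $B_1$, where $g\ge1/M$ and $\norm g_{C^{0,1}}\le M$, and let $0\in\partial\{w>0\}$. For each $c>0$ there is $r_0(M,c)>0$ with the following property. If $|\{w=0\}\cap B_r|\ge cr^2$ for some $r<r_0$, then near $0$ the set $\{w>0\}$ is a $C^1$ domain and $w$ is $C^2$ up to its boundary.
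\item \cite{KN} Let $w$ be $C^2$ up to a $C^1$ boundary arc on which $w=|\nabla w|=0$. If $w$ solves a linear second order elliptic equation with analytic coefficients and an analytic right side that does not vanish, then the arc is analytic. Consequently $w$ is smooth up to the arc.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{exotic}]
Let $\delta>0$ be small; the constants below do not depend on it. By Lemma \ref{seed}, the conditions $\norm{H-H^*}<\delta^2$ and $P_H(\omega)<0$ define a nonempty open subset of $\mathcal V$. The elements of $\mathcal V$ have no common zero on $S$, since they include the zonal harmonic, $\rho^{18}\cos18\theta$ and $\rho^{18}\sin18\theta$. By the parametric form of Sard's theorem, we can fix an $H$ in this open set for which $0$ is a regular value. Note that $P_H\ge cd^2-C\delta^2$ on $\overline O$.

Let $\Gamma$ be the Dirichlet Green operator of $-L$ on $O$. Its kernel is nonnegative. For $x$ and $x'$ near the center of the same disc, the kernel is at least $c\log(1/|x-x'|)$, and its gradient is at most $C/|x-x'|$.

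\emph{A fixed point problem.} Let $\mathcal X$ be the set of pairs $(Y,\mu)$, where $Y\in\mathcal Y$ satisfies $|Y|\le\delta$, and $\mu\ge0$ is a measure of mass $\norm\mu\le\delta$ supported in $\{d\le\delta^{1/3}\}$. This set is convex and weak-$*$ compact. For such a pair put $F=-L(\eta\Gamma\mu)-\mu$. This function is smooth and is supported in $\supp\nabla\eta$, away from $\supp\mu$. It depends continuously on $\mu$, and
\begin{equation}\label{Fmu}
\norm F\le C\norm\mu,\qquad\int FY=-\int Y\,d\mu .
\end{equation}
Take $\beta$, $f$ and $W$ from Proposition \ref{outer}. By \eqref{close}, $W>0$ on $\partial O$. Let $w_0$ minimize the strictly convex functional $\int_O(\frac12|\nabla w_0|^2-210w_0^2+Hw_0)$ among nonnegative functions equal to $W$ on $\partial O$. This is a standard obstacle problem. Its solution is $C^1$, depends continuously on the boundary data, and satisfies
\[
Lw_0=H-\mu',\qquad\mu'=H\chi_K,\qquad K=\{w_0=0\}.
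\]
Thus $w_0=h+\Gamma\mu'$, where $Lh=H$ in $O$ and $h=W$ on $\partial O$. By \eqref{close}, $h-P_H-Y=O(\delta^2+\norm\mu)$, uniformly on $O$ and in $C^2$ on compact subsets. Hence
\[
cd^2+Y+\Gamma\mu'\le C(\delta^2+\norm\mu)\quad\text{on }K .
\]
It follows first that $d\le C\sqrt\delta$ on $K$. Each disc carries a third of the mass of $\mu'$, so the lower bound on the kernel then gives
\begin{equation}\label{log}
Y+c\log(1/\delta)\norm{\mu'}\le C(\delta^2+\norm\mu)\quad\text{on }K .
\end{equation}
In particular $\norm{\mu'}\le\delta$ when $\delta$ is small.

Let $\pi_\delta$ be the radial retraction of $\mathcal Y$ onto $\{|Y|\le\delta\}$. We have shown that $(Y,\mu)\mapsto(\pi_\delta(Y+\beta),\mu')$ maps $\mathcal X$ continuously into itself. By the Schauder--Tychonoff theorem it has a fixed point. There $\mu'=\mu$ and $\beta=tY$ with $t\ge0$, and $\beta=0$ unless $|Y|=\delta$. But if $|Y|=\delta$, then \eqref{quartic}, \eqref{Fmu} and \eqref{log} give
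\[
0\le\int\eta\beta Y\le-c\delta^4+C\delta^2\norm\mu-\big(c\log(1/\delta)-C\big)\norm\mu^2 .
\]
For small $\delta$, the right side is a negative definite form in $(\delta^2,\norm\mu)$, which is a contradiction. So $\beta=0$.

\emph{The solution.} Put $w=W+\eta\Gamma\mu$ in $G_f$, and $w=0$ elsewhere. Then $Lw=H-\mu$ in $G_f$. In $O$, the functions $w$ and $w_0$ solve the same Dirichlet problem, so they agree. Thus \eqref{cone} holds with $G=G_f\setminus K$. We have $G\subset\{y>-C\delta\}$, and $H>0$ on $\partial G$.

If $K$ had measure zero, then $F=0$, and \eqref{quartic} would force $Y=0$. By \eqref{close} we would have $w_0=P_H$ in $O$, although $P_H(\omega)<0$. So $|K|>0$. Since $G$ contains $\{y>C\delta\}\setminus O$ but omits a set of positive measure in each disc of $O$, it is not a hemisphere.

\emph{Regularity.} The curve $\partial G_f$ is analytic by (R2). Let $K_0$ be the part of $K$ near $\omega$, and work in a conformal chart. On $K_0$ we have $\nabla w=0$, so
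\[
|\nabla h|=|\nabla\Gamma\mu|\le C\sup_x\int_{K_0}\frac{dx'}{|x-x'|}\le C|K_0|^{1/2}.
\]
Near $\omega$, the function $h$ is $C^2$ close to $P_{H^*}$, and hence uniformly convex. Therefore $\diam K_0\le C|K_0|^{1/2}$. In other words, $K_0$ fills a fixed fraction of the disc of radius $\diam K_0\le C\sqrt\delta$ about any of its points.

In the chart, $\Delta w=g\chi_{\{w>0\}}$, where $g$ is $H-420w$ times the conformal factor. As $\delta\to0$ we have $w\to P_{H^*}$ in $C^1$ near $\omega$. So $g$ is positive and Lipschitz in a fixed neighborhood of $\omega$, uniformly in $\delta$. For small $\delta$, (R1) and then (R2) apply at every point of $\partial K_0$.
\end{proof}

\section{Proof of Theorem \ref{example}}\label{secexample}
Take $(H,G,w)$ from Theorem \ref{exotic}, and let $\mathcal C$ be the cone over $G$. In this section $r=|x|$, and $H$ and $w$ are regarded as functions of $x/r$. Let $r^{18}J(r)$ be the multiple of the spherical Bessel function $j_{18}(kr)$ for which $J(0)=1$. By the Funk--Hecke formula, $v=r^{18}J(r)H$ is a Herglotz wave. Fix $R>0$ such that $J>0$ on $[0,3R]$.

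Near the vertex the variables separate exactly. For small $\tau\ne0$, the problem
\[
\sigma''+\frac{42}r\sigma'+k^2\sigma=\frac{\sigma^2}J,\qquad\sigma(0)=\tau,\quad\sigma'(0)=0
\]
has a solution on $[0,3R]$, obtained by iterating the equivalent Volterra equation. It is a radial solution of a semilinear elliptic equation in $\R^{43}$. So it is a smooth even function of $r$, and each of its derivatives is $O(\tau)$. By \eqref{cone},
\begin{equation}\label{local}
(\Delta+k^2)(r^{20}\sigma w)=r^{20}\frac{\sigma^2}Jw+r^{18}\sigma H\chi_{\mathcal C}=\frac\sigma J\,\chi_{\mathcal C}\,(v+r^{20}\sigma w).
\end{equation}
This is \eqref{helm} in $B_{3R}$, with the smooth radial function $\varphi=\sigma/(k^2J)$.

It remains to cut off. As in \cite{SS21}, we define the contrast by dividing by the total wave; here we must also deal with its zeros. Let $\eta_1(r)$ be smooth, equal to one for $r\le R$ and to zero for $r\ge2R$. Put
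\[
U_1=v+\eta_1r^{20}\sigma w,\qquad\mathcal E=(\Delta+k^2)U_1,\qquad A=\overline{\mathcal C}\cap\{R/2\le r\le3R\}.
\]
On $A$, the functions $U_1-v$ and $\mathcal E$ are smooth, and each of their derivatives is $O(\tau)$. The zeros of $v$ in $A$ stay away from $\partial\mathcal C$, and $\nabla v\ne0$ at each of them. The same is then true of $U_1$ for small $\tau$.

Choose a smooth $\eta_2$, compactly supported in the interior of $A\cap\{\nabla v\ne0\}$, and equal to one near the zeros of $v$ in $A\cap\{R\le r\le2R\}$. Define
\[
U_2=U_1-\frac{\eta_2\mathcal E}{2|\nabla U_1|^2}\,U_1^2 .
\]
For small $\tau$, the functions $U_2$ and $U_1$ have the same zeros in $A$, and the same nonzero gradient there. At these zeros,
\[
(\Delta+k^2)U_2=(1-\eta_2)\mathcal E=0 .
\]
Indeed, $\eta_2=1$ if $R\le r\le2R$, while $\mathcal E=\sigma U_1/J$ for $r\le R$ by \eqref{local}, and $\mathcal E=0$ for $r\ge2R$.

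Hence $\varphi=(\Delta+k^2)U_2/(k^2U_2)$ is smooth on $A$, and it is $O(\tau)$. It agrees with $\sigma/(k^2J)$ near $r=R/2$ and vanishes near $r=3R$. Since $\partial\mathcal C$ is smooth away from the vertex, these definitions of $\varphi$ on $\overline{\mathcal C}$ extend to a function in $C_c^\infty(\R^3)$ that vanishes on $\mathcal C\setminus B_{3R}$. We have $\varphi(0)=\tau/k^2\ne0$, and $|\varphi|<1$ on $\mathcal C$ for small $\tau$.

The function $u=U_2-v$ belongs to $H^2(\R^3)$, vanishes outside $\mathcal C\cap B_{3R}$, and solves \eqref{helm} with $m=\varphi\chi_{\mathcal C}$. Having compact support, it is the outgoing scattered wave, and its far field is zero. \qed

\end{document}
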